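\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Convex equations with random data]{Optimal rate of homogenization for convex fully nonlinear equations with random data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35B27; 35J60; 60H25}
\keywords{Stochastic homogenization, Bellman equation, corrector, Green's function, maximum principle}

\begin{abstract}
Let $u^\e$ solve the Dirichlet problem for $F(D^2u^\e,x/\e)=f$, where $F$ is uniformly elliptic, convex and smooth in the Hessian, and depends locally on independent random variables. We prove that the effective operator is smooth and that the homogenization error is $O(\e)$ in dimension $n\ge3$ and $O(\e^{1-\delta})$, for every $\delta>0$, in dimension two. The exponent $1$ is optimal. For Bellman operators that are not smooth in the Hessian we obtain the sharp size of the corrector at almost every matrix.
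\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Dirichlet problem
\begin{equation}\label{dir}
F(D^2u^\e,x/\e,\omega)=f\quad\mbox{in }U,\qquad u^\e=g\quad\mbox{on }\partial U,
\end{equation}
where $U\subset\R^n$, $n\ge2$, and $F$ is a random uniformly elliptic operator which is convex in the Hessian. As $\e\to0$ the solutions converge to the solution of a deterministic problem
\begin{equation}\label{hom}
\bar F(D^2u)=f\quad\mbox{in }U,\qquad u=g\quad\mbox{on }\partial U.
\end{equation}
We want to find the optimal rate of this convergence.

Equations of this type describe the optimal control of a diffusion in a random medium. Convergence is due to Papanicolaou-Varadhan \cite{PV} and Yurinskii \cite{Y} for linear equations, and to Caffarelli-Souganidis-Wang \cite{CSW} for fully nonlinear ones. Caffarelli and Souganidis \cite{CS} obtained a rate slower than any power of $\e$. Armstrong and Smart \cite{AS} improved it to $\e^\alpha$, with a small exponent $\alpha$ that depends on the ellipticity. Sharp estimates are available for linear equations (Armstrong-Lin \cite{AL}, Guo-Tran \cite{GT}), for nonlinear equations in divergence form (Fischer-Neukamm \cite{FN}) and for periodic media (Kim-Lee \cite{KL}). For nonlinear random equations in nondivergence form the rate of \cite{AS} is the best one known to us, even when $F$ is smooth and convex.

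Our hypotheses are as follows. Let $\omega=(\omega_z)_{z\in\Z^n}$ be independent and identically distributed, and let $\tau_z$ be the shift by $z$. There is $K\ge1$ such that, for all symmetric matrices $M,N$, all $x,y\in\R^n$ and all $z\in\Z^n$,
\begin{align}\label{F}
&F(M,x+z,\omega)=F(M,x,\tau_z\omega),\\
&F(\cdot,x,\omega)\mbox{ is convex and depends only on }\{\omega_z;\ |z-x|\le K\},\nonumber\\
&\tr N\le F(M+N,x,\omega)-F(M,x,\omega)\le K\tr N\quad\mbox{if }N\ge0,\nonumber\\
&|F(0,x,\omega)|\le K,\quad |F(M,x,\omega)-F(M,y,\omega)|\le K(1+|M|)|x-y|.\nonumber
\end{align}
We call $F$ \emph{smooth} if for every $k\ge1$ there is a constant $K_k$ with
\begin{equation}\label{S}
|D_M^kF|+|D_xD_M^kF|\le K_k(1+|M|)^{K_k}.
\end{equation}
Bellman operators $\max_j(\tr(a_j(x)M)+f_j(x))$ are the model for (\ref{F}). Their regularizations $\log\sum_j\exp(\tr(a_j(x)M)+f_j(x))$ also satisfy (\ref{S}). Concave operators are covered by passing to $-F(-M,x,\omega)$. From now on we omit $\omega$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb P)$. The main result is:

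\begin{thm}\label{thm1}
Assume (\ref{F}) and (\ref{S}). Then $\bar F\in C^\infty$. If $U$ is a smooth bounded domain and $f,g\in C^\infty(\bar U)$, then for all $p<\infty$, $\delta>0$ and $\e\in(0,1]$,
$$\Big\|\sup_U|u^\e-u|\Big\|_p\le\begin{cases}C\e,& n\ge3,\\ C\e^{1-\delta},& n=2,\end{cases}$$
where $C$ depends on $p,\delta,U,f,g$ and the law of $F$.
\end{thm}

The proof rests on an estimate that does not need (\ref{S}). For a symmetric matrix $A$ and $R\ge1$, the approximate corrector $\phi=\phi^A_R$ is the bounded solution of
\begin{equation}\label{cor}
F(A+D^2\phi,x)=\bar F(A)+R^{-2}\phi\quad\mbox{in }\R^n.
\end{equation}
Let $\mu(R)$ be $R$, $R^{1/2}$, $(\log 2R)^{1/2}$ or $1$ according as $n=2$, $3$, $4$ or $n\ge5$.

\begin{thm}\label{thm2}
Assume (\ref{F}), and let $p<\infty$, $R\ge1$, $x\in\R^n$.

(i) For every $A$ and $\delta>0$ we have $\|\phi^A_R(x)\|_p\le C(n,K,|A|,p,\delta)R^{1+\delta}$.

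(ii) Suppose that for some matrix $\bar a$ and some $\Lambda>0$,
\begin{equation}\label{quad}
\bar F(A+M)\le\bar F(A)+\tr(\bar aM)+\Lambda|M|^2\quad\mbox{for }|M|\le1.
\end{equation}
Then $\|\phi^A_R(x)\|_p\le C(n,K,|A|,p,\Lambda)\mu(R)$. If in addition $n\ge5$, the equation $F(A+D^2\phi,x)=\bar F(A)$ has a stationary solution.
\end{thm}

\begin{rem}
The operator $\bar F$ is convex and Lipschitz, so (\ref{quad}) holds for almost every $A$ by Alexandrov's theorem. For smooth $F$ it holds for every $A$.
\end{rem}

The rates are sharp. Linear periodic operators satisfy our hypotheses, and for them the error in (\ref{dir}) can be of exact order $\e$, see Guo-Tran-Yu \cite{GTY}. If $F=\tr M+\sum_z\omega_z\xi(x-z)$, with a bump function $\xi$ and bounded nonconstant $\omega_z$, then $\phi^A_R(0)$ is a linear function of $\omega$ whose standard deviation is comparable to $\mu(R)$.

The obstacle in the nonlinear case is the linearized operator. Its coefficients $D_MF(A+D^2\phi,x)$ depend on the whole medium, so the linear theory does not apply to it. We get around this with an idea from the Monge-Amp\`ere equation. Caffarelli-Li \cite{CL} and Teixeira-Zhang \cite{TZ} observe that, by concavity, an increment of a solution satisfies a one-sided linearized inequality with no quadratic remainder. In \cite{TZ} the defect in the data then appears as a source term and is controlled by a Green's function. We apply this to two increments of $\phi$. The increment in $A$ is a one-sided corrector for the linearized operator, see (\ref{key1}), and this is enough to give its Green's function the Euclidean decay. The increment under a local change of the medium is bounded above by that Green's function, see (\ref{key2}), and an upper bound is enough for concentration.

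The general plan, which combines large-scale regularity, Green's function bounds and concentration, is that of Gloria-Otto \cite{GO} and Armstrong-Lin \cite{AL}. Step one below is the iteration of Avellaneda-Lin \cite{AvL} in the form given in \cite{AL}. In divergence form, the relation between linearization, homogenization and regularity of the effective operator was studied by Armstrong-Ferguson-Kuusi \cite{AFK}.

Some questions are left open. We do not remove the factor $\e^{-\delta}$ in the plane, we do not find the best rate in (\ref{dir}) without (\ref{S}), and the method says nothing about nonconvex operators.

The proof has five steps. In step one we bound the Hessian of $\phi$. In step two we show that $\bar F$ is differentiable when $F$ is smooth. Step three treats the linearized operator and gives the smoothness of $\bar F$. The Green's function and Theorem \ref{thm2} occupy step four, and Theorem \ref{thm1} is completed in step five.

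\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We write $A:B=\tr(AB)$, and $\ell$ always denotes an affine function. A matrix field $b$ is \emph{admissible} if $I\le b\le KI$. For $C^2$ functions $v_1,v_2$ we have $F(D^2v_1,x)-F(D^2v_2,x)=b:D^2(v_1-v_2)$ with $b$ admissible. The function $\pi(x)=|x|^2+(2nK+1)R^2$ satisfies
\begin{equation}\label{bar}
R^{-2}\pi-b:D^2\pi\ge1+|x|^2/R^2.
\end{equation}
Hence $R^{-2}-b:D^2$ obeys the maximum principle for bounded functions in unbounded domains. In particular $|\phi^A_R|\le C(1+|A|)R^2$, and $\phi^A_R$ is \emph{stationary}, that is, $\phi(x+z,\omega)=\phi(x,\tau_z\omega)$ for $z\in\Z^n$. We use two groups of known results.

\medskip

\emph{Theorem A (Armstrong-Smart): There are a deterministic operator $\bar F$, with the same ellipticity as $F$, and constants $\alpha_0,c,C>0$ depending only on $n$ and $K$, with the following property. Let $r,s\ge1$, $\lambda\in\R$ and $|\lambda|+\|g\|_{C^{0,1}(\partial B_1)}\le s$. If $F(D^2v,rx)=\lambda=\bar F(D^2\bar v)$ in $B_1$ and $v=\bar v=g$ on $\partial B_1$, then
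$$\mathbb P\Big(\sup_{B_1}|v-\bar v|>Csr^{-\alpha_0}\Big)\le Ce^{-cr}.$$}

This is \cite[Theorem 1.1]{AS} for the operator $s^{-1}(F(sM,x)-\lambda)$, after a dilation that makes the range of dependence one.

\medskip

\emph{Theorem B (see \cite{CC}, and \cite{Lin} for (b)): There are $\gamma,q\in(0,1)$ and $C$, depending only on $n$ and $K$, such that:}

\emph{(a) (Alexandrov-Bakelman-Pucci) If $b$ is admissible, $\kappa\ge0$ and $\kappa w-b:D^2w\le h$ in a bounded domain $D$, then $\sup_Dw\le\sup_{\partial D}w^++C\,{\rm diam}(D)\|h\|_{L^n(D)}$.}

\emph{(b) (Krylov-Safonov, Lin) If $w\in C^2$ and $b:D^2w=h$ in $B_2$, then
$$\|w\|_{C^\gamma(B_1)}+\|D^2w\|_{L^q(B_1)}\le C(\|w\|_{L^\infty(B_2)}+\|h\|_{L^n(B_2)}).$$}

\emph{(c) (Evans-Krylov, Caffarelli) If $F(D^2w,x)=h$ in $B_2$, then
$$\|w\|_{C^{2,\gamma}(B_1)}\le C(1+\|w\|_{L^\infty(B_2)}+\|h\|_{C^\gamma(B_2)}).$$
The term $1$ can be omitted if $F$ does not depend on $x$ and $F(0)=0$.}

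\medskip

We also use the linear Schauder estimate. By scaling, its constant is at most a power of the $C^\gamma$ norm of the coefficients. For $z\in\Z^n$ and a stationary field $h$ we set
$$[h]_z=\|h\|_{C^\gamma(B_{K+n}(z))},\qquad\langle h\rangle_p=\Big(\E\int_{[0,1]^n}|h|^p\Big)^{1/p}.$$
We fix an arbitrary $K_0\ge1$ and consider $|A|\le K_0$. Constants may depend on $K_0$.

\medskip
\noindent{\bf Step one: The Hessian of the corrector}
\medskip

\begin{lem}\label{flat}
There are $\alpha\in(0,1)$ and a stationary family of random variables $\X(z)\ge2(K+n)$, $z\in\Z^n$, with finite moments of all orders, such that for all $|A|\le K_0+1$ and $R\ge1$ the function $\phi=\phi^A_R$ satisfies
\begin{align}
&\sup_{B_R(z)}|\phi|\le CR^{2-\alpha}&&\mbox{if }R\ge\X(z),\label{f1}\\
&\inf_\ell\sup_{B_r(z)}|\phi-\ell|\le Cr^{2-\alpha}&&\mbox{if }\X(z)\le r\le R,\label{f2}\\
&[D^2\phi]_z\le C\X(z)^2.\label{f3}
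\end{align}
The constants and the moment bounds depend only on $n,K,K_0$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{flat}}: We may take $z=0$. First we make Theorem A uniform in the data. Let $s_0=s_0(n,K,K_0)$ be large. Every pair $(\lambda,g)$ with $|\lambda|+\|g\|_{C^\gamma(\partial B_1)}\le s_0$ is within $C\tau^\gamma$, in the sup norm, of one of $\exp(C\tau^{-n})$ fixed pairs of Lipschitz norm at most $C/\tau$. Take $\tau=r^{-\min\{\alpha_0,1/n\}/2}$. A union bound and the comparison principle show that, outside an event of probability $Ce^{-cr}$,
\begin{equation}\label{H}
\sup_{B_1}|v-\bar v|\le Cr^{-\alpha}\quad\mbox{for all these pairs }(\lambda,g).
\end{equation}
Thus there is $\X$ with finite moments such that (\ref{H}) holds for all dyadic $r\ge\X/4$. We are free to assume that $\X$ exceeds a large constant.

Let $P_0=\frac12x\cdot Ax$, let $R\ge\X$, and let $\rho\in[R^{1+\alpha/4},2R^{1+\alpha/4})$ be dyadic. Solve $F(A+D^2\chi,x)=\bar F(A)$ in $B_\rho$ with $\chi=0$ on $\partial B_\rho$. The homogenized solution corresponding to $P_0+\chi$ is $P_0$, so $|\chi|\le C\rho^{2-\alpha}$. The function $w=\phi-\chi$ satisfies $R^{-2}w-b:D^2w=-R^{-2}\chi$, and $|w|\le CR^2$ on $\partial B_\rho$. By (\ref{bar}),
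$$|w|\le C\rho^{2-\alpha}+CR^2\rho^{-2}\pi\le CR^{2-\alpha/2}\quad\mbox{in }B_R.$$
This is (\ref{f1}), after replacing $\alpha$ by $\alpha/2$. It follows that
\begin{equation}\label{alg}
\|R^{-2}\phi^A_R(x)\|_p\le C_pR^{-\alpha}.
\end{equation}
The function $\Phi^A_R=\phi^A_R+R^2\bar F(A)$ solves $R^{-2}\Phi=F(A+D^2\Phi,x)$, so it is convex in $A$ by the comparison principle. By (\ref{alg}), $\bar F$ is convex too.

Next let $u=P_0+\phi$, so that $|F(D^2u,x)-\bar F(A)|\le CR^{-\alpha}$ in $B_R$. Let $r_0\in(R/2,R]$ be dyadic and let $r_k=\theta^kr_0$, with $\theta$ a small dyadic number. As long as $r_k\ge\X/2$ we construct quadratic polynomials $P_k$ with
$$\bar F(D^2P_k)=\bar F(A),\quad\sup_{B_{r_k}}|u-P_k|\le C_1r_k^{2-\alpha},\quad|D^2P_k-A|\le C_2r_k^{-\alpha}.$$
The case $k=0$ is (\ref{f1}). Suppose that $P_k$ is given. Since $\X$ is large, $u$ is within $(K_0+2)r_k^2$ of an affine function in $B_{r_k}$. By Theorem B(b) the rescaled boundary values of the difference on $\partial B_{r_k/2}$ are covered by (\ref{H}), with $s_0$ independent of $C_1$ and $C_2$. Hence the solution of $\bar F(D^2\bar v)=\bar F(A)$ in $B_{r_k/2}$ with boundary values $u$ satisfies $|u-\bar v|\le Cr_k^{2-\alpha}$. Let $P_{k+1}$ be the second order Taylor polynomial of $\bar v$ at $0$. Theorem B(c), applied to $\bar v-P_k$, gives
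\begin{align*}
\sup_{B_{r_{k+1}}}|u-P_{k+1}|&\le\big(C\theta^{2+\gamma}(C_1+C)+C\big)r_k^{2-\alpha},\\
|D^2P_{k+1}-D^2P_k|&\le C(C_1+C)r_k^{-\alpha}.
\end{align*}
The induction closes if we choose $\theta$ small, then $C_1$ large, then $C_2$ large. This proves (\ref{f2}).

Finally, $\phi$ is within $C\X^2$ of an affine function in $B_{2(K+n)}$. This follows from (\ref{f2}) if $R\ge\X$, and from $|\phi|\le CR^2$ otherwise. The function $R^{-2}\phi$ is bounded in $C^\gamma$ by Theorem B(b). So (\ref{f3}) follows from Theorem B(c). $\Box$

\medskip
\noindent{\bf Step two: Differentiability of $\bar F$}
\medskip

\begin{lem}\label{abp}
Let $w$ be a stationary $C^2$ field, bounded by a deterministic constant. Suppose $b:D^2w=\lambda+h$, with $b$ admissible, $\lambda\in\R$ and $h$ stationary. Then $|\lambda|+\langle D^2w\rangle_q\le C\langle h\rangle_n$. Consequently every such $w$ satisfies
\begin{equation}\label{test}
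|\bar F(M)-\lambda|\le C\langle F(M+D^2w,x)-\lambda\rangle_n\quad\mbox{for all }M\mbox{ and }\lambda,
\end{equation}
with $C=C(n,K)$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{abp}}: We may assume $\lambda\ge0$. Theorem B(a), applied in $B_\rho$ to $w+\frac{\lambda}{2nK}(\rho^2-|x|^2)$, gives $\lambda\rho^2\le C\sup|w|+C\rho\|h\|_{L^n(B_\rho)}$. Take expectations, divide by $\rho^2$ and let $\rho\to\infty$. The bound for $D^2w$ follows in the same way from Theorem B(b), rescaled to $B_\rho$. For (\ref{test}), apply the first part to $w-\phi^M_R$ and let $R\to\infty$, using (\ref{alg}). $\Box$

\medskip

Lemma \ref{abp}, applied to $\phi^A_R-\phi^A_{R'}$, and (\ref{alg}) show that $N_R=A+D^2\phi^A_R$ is Cauchy in measure as $R\to\infty$. By (\ref{f3}) there is a stationary field $N$ such that
\begin{equation}\label{N}
\langle N_R-N\rangle_p\to0\ \mbox{ for all }p,\qquad[N]_z\le C\X(z)^2,\qquad F(N,x)=\bar F(A).
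\end{equation}

In the rest of this step and in step three $F$ is smooth. Set $a_\infty=D_MF(N,x)$ and fix a symmetric matrix $E$. For $T\ge1$ let $\psi_T$ be the bounded solution of
$$T^{-2}\psi_T=a_\infty:(E+D^2\psi_T)\quad\mbox{in }\R^n.$$
It is stationary. By Schauder's estimate $[D^2\psi_T]_0$ has finite moments of all orders. The functions $v_T=T^{-2}\psi_T$ are uniformly bounded, and $|v_T(x)-v_T(y)|\le C(|x-y|/T)^\gamma$ by Theorem B(b). So a weak limit of $v_T(0)$ in $L^n(\mathbb P)$, as $T\to\infty$, is shift invariant, and by ergodicity it is a constant $\lambda$. By Mazur's lemma, for each $\eta>0$ there is a finite convex combination $\psi$ of the $\psi_T$ with
$$\langle a_\infty:(E+D^2\psi)-\lambda\rangle_n\le\eta.$$
For $|t|\le1$, Taylor's formula and (\ref{S}) give
$$F(N_R+t(E+D^2\psi),x)=\bar F(A)+R^{-2}\phi^A_R+tD_MF(N_R,x):(E+D^2\psi)+t^2\Xi,$$
where $\langle\Xi\rangle_n\le C_\eta$ uniformly in $R$ and $t$. Apply (\ref{test}) with $M=A+tE$ and $w=\phi^A_R+t\psi$, and let $R\to\infty$. We obtain
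$$|\bar F(A+tE)-\bar F(A)-t\lambda|\le C\eta|t|+C_\eta t^2.$$
Since $\eta$ is arbitrary, $\bar F$ has a two-sided derivative in every direction at every point. A convex function with this property is $C^1$.

\medskip
\noindent{\bf Step three: The linearized operator}
\medskip

Set
$$a=D_MF(A+D^2\phi^A_R,x),\qquad\LL=R^{-2}-a:D^2.$$
Let $\bar a$ be a constant admissible matrix and let $\beta=\alpha/8$. Let $\mathcal E$ consist of the elements of an orthonormal basis of the symmetric matrices together with their negatives. For $r\ge1$ define
$$\eta(r)=t+\max_{E\in\mathcal E}\Big(\frac{\bar F(A+tE)-\bar F(A)}t-\bar a:E\Big)^+,\qquad t=r^{-\beta}.$$
Since $\X$ has all moments, there is a stationary family $\Y(z)\ge\X(z)$, also with all moments, such that $\X(z')\le r^{\alpha/4}$ whenever $r\ge\Y(z)$ and $|z'-z|\le r+n$. We write $\Y=\Y(0)$. The next lemma says that $a$ homogenizes to $\bar a$.

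\begin{lem}\label{comp}
Let $\Y\le r\le R$, let $D\subset B_r$ be open, let $h\in C^4(\bar B_r)$ and put $\Gamma=\max_{2\le j\le4}r^j\sup|D^jh|$. If $w\in C^2(D)\cap C(\bar D)$, $\kappa\ge0$ and
$$a:D^2w\ge-\kappa,\qquad\bar a:D^2h\le0\qquad\mbox{in }D,$$
then
$$\max_{\bar D}(w-h)\le\max_{\partial D}(w-h)+C\eta(r)\Gamma+C\kappa r^2.$$
The constant does not depend on the constants in (\ref{S}).
\end{lem}

\noindent{\bf Proof of Lemma \ref{comp}}: Let $t=r^{-\beta}$ and $\chi_E=(\phi^{A+tE}_R-\phi^A_R)/t$ for $E\in\mathcal E$. The graph of $F(\cdot,x)$ lies above its tangent plane. Hence, by (\ref{cor}) and (\ref{f1}), in $B_R$ we have
\begin{align}\label{key1}
a:(E+D^2\chi_E)&\le\frac{F(A+tE+D^2\phi^{A+tE}_R,x)-F(A+D^2\phi^A_R,x)}t\\
&\le\bar a:E+C\eta(r).\nonumber
\end{align}
Subtract from $\chi_E$ the affine function given by (\ref{f2}). In $B_r$ we then have $|\chi_E|\le Cr^{2-\alpha}/t$, and $|D^2\chi_E|\le Cr^{\alpha/2}/t$ by (\ref{f3}). By interpolation,
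\begin{equation}\label{small}
r^{-2}|\chi_E|+r^{-1}|\nabla\chi_E|\le Cr^{-\alpha/4}/t\le C\eta(r)\quad\mbox{in }B_r.
\end{equation}
The functions $c_E=\frac12(\Gamma r^{-2}+D^2h:E)$ are nonnegative and satisfy $\sum_{E\in\mathcal E}c_EE=D^2h$. Let $\tilde h=h+\sum_Ec_E\chi_E$. Then $|\tilde h-h|\le C\eta(r)\Gamma$, and by (\ref{key1}) and (\ref{small}),
\begin{align*}
a:D^2\tilde h&=\sum_E\big(c_E\,a:(E+D^2\chi_E)+2a\nabla c_E\cdot\nabla\chi_E+\chi_E\,a:D^2c_E\big)\\
&\le\bar a:D^2h+C\eta(r)\Gamma r^{-2}.
\end{align*}
The maximum principle for $w-\tilde h+C(\kappa+\eta(r)\Gamma r^{-2})|x|^2$ finishes the proof. $\Box$

\medskip

For the rest of this step take $\bar a=D\bar F(A)$. By step two, $\eta(r)\to0$ as $r\to\infty$, uniformly in $|A|\le K_0$. For a family $h=h^A_R$ of stationary fields we write $h\prec R^s$ if, for all $p$, $\delta>0$ and $K_0$,
$$\|[h]_0\|_p\le CR^{s+\delta}\quad\mbox{for all }R\ge1,\ |A|\le K_0.$$
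Such bounds can be multiplied. By (\ref{f3}) and (\ref{S}), $D_M^kF(A+D^2\phi,x)\prec1$ for all $k\ge1$.

\begin{lem}\label{reg}
If $w$ is bounded and $\LL w=h\prec R^s$, then
$$w\prec R^{s+2},\qquad\nabla w\prec R^{s+1},\qquad D^2w\prec R^s.$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{reg}}: Let $S=\sup_x|h(x)|/(1+|x|^2/R^2)$. Summing over $\Z^n$ gives $\E S^p\le CR^n\E[h]_0^p$ for $p>n$. Hence $\|S\|_p\le CR^{s+\delta}$ for all $p$ and $\delta$. By (\ref{bar}) we have $|w|\le S\pi$, so $|a:D^2w|\le CS$ in $B_R$.

Let $e(r)=\inf_\ell\sup_{B_r}|w-\ell|$. Fix $r\in[\Y,R]$, subtract the best $\ell$ from $w$, and put $H=e(r)+r^2S$. For $\tau<1/4$ let $v$ solve $\bar a:D^2v=0$ in $B_{r/2}$, with boundary values the mollification of $w$ at scale $\tau r$. Then $|v|\le e(r)$, and $|w-v|\le C\tau^\gamma H$ on $\partial B_{r/2}$ by Theorem B(b). Moreover $v$ extends to $B_r$ with $\Gamma\le C\tau^{-5}H$. Apply Lemma \ref{comp} to $\pm w$ and $\pm v$, and approximate $v$ by its tangent plane at $0$. For $\theta\le1/4$ this gives
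$$e(\theta r)\le C\big(\theta^2+\tau^\gamma+\tau^{-5}\eta(r)\big)H+Cr^2S.$$
Given $\delta$, choose $\theta$, then $\tau$, then a large $r_\delta$, so that
$$e(\theta r)\le\theta^{2-\delta}e(r)+Cr^2S\quad\mbox{for }r_*:=\max\{\Y,r_\delta\}\le r\le R.$$
Since $e(R)\le CR^2S$, iteration yields $e(r_*)\le CR^\delta r_*^2S$. If $r_*>R$ the same bound follows from $|w|\le S\pi$.

Now apply Schauder's estimate to $a:D^2w=R^{-2}w-h$ in $B_{2(K+n)}$. There $R^{-2}w$ has $C^\gamma$ norm at most $CS$, by Theorem B(b), and $a\prec1$. We get $D^2w\prec R^s$. By stationarity and a union bound, the supremum of $|D^2w|$ over $B_{CR}$ obeys the same moment bounds. The estimate of $\nabla w$ follows by interpolation with $|w|\le S\pi$. $\Box$

\medskip

By the implicit function theorem in $C^{2,\gamma}(\R^n)$, the function $\Phi^A_R=\phi^A_R+R^2\bar F(A)$ depends smoothly on $(A,R)$. A first derivative in the direction $E$ satisfies $\LL\partial_E\Phi=a:E$. For $k\ge2$, $\LL\partial_A^k\Phi$ is a sum of terms
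$$D_M^jF(N_R,x)[\partial_A^{k_1}N_R,\dots,\partial_A^{k_j}N_R],\qquad j\ge2,\quad1\le k_i<k.$$
Lemma \ref{reg} and induction give
\begin{equation}\label{dA}
\partial_A^k\Phi\prec R^2,\qquad\partial_A^kN_R\prec1\qquad\mbox{for all }k.
\end{equation}
Taylor's formula gives, for a smooth function $\Theta(A)$ with values in a Banach space, $k<m$ and $0<\tau\le1$,
\begin{equation}\label{int}
\sup_{|A|\le K_0}\|\partial^k\Theta\|\le C\sup_{|A|\le K_0+1}\big(\tau^{-k}\|\Theta\|+\tau^{m-k}\|\partial^m\Theta\|\big).
\end{equation}
Let $\bar F_R(A)=R^{-2}\E\Phi^A_R(0)$. By (\ref{alg}), $|\bar F_R-\bar F|\le CR^{-\alpha}$. By (\ref{dA}), every derivative of $\bar F_R$ is $O(R^\delta)$ for every $\delta$. Apply (\ref{int}) to $\bar F_{2R}-\bar F_R$, with $\tau=R^{-\alpha/(2k)}$ and $m$ large. This gives $|\partial^k(\bar F_{2R}-\bar F_R)|\le CR^{-\alpha/2}$. Summing over dyadic $R$ we conclude that $\bar F\in C^\infty$.

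\medskip
\noindent{\bf Step four: The Green's function and the proof of Theorem \ref{thm2}}
\medskip

Here we assume only (\ref{F}). Fix $R$ and mollify $F$ in $M$ at scale $R^{-2}$. The new operator is smooth and satisfies (\ref{F}) with a larger $K$ that does not depend on $R$. By comparison, $\bar F$ changes by at most $CR^{-2}$ and $\phi^A_R$ by at most $C$. So it suffices to prove the estimates for the new operator, with constants independent of those in (\ref{S}). For this reason we use only Lemmas \ref{flat}--\ref{comp} in the estimates. In case (ii), $\bar a$ is the gradient at $A$ of the original $\bar F$, so it is admissible, and (\ref{quad}) gives
\begin{equation}\label{eta}
\eta(r)\le Cr^{-\beta}+CR^{-2}r^\beta\le Cr^{-\beta}\quad\mbox{for }1\le r\le R.
\end{equation}
In case (i) we put $\bar a=I$.

Fix a smooth function $\xi$ supported in $B_{2K}$, with $0\le\xi\le1$ and $\xi=1$ on $\bar B_K$. Let $G_z\ge0$ be the bounded solution of $\LL G_z=\xi(\cdot-z)$.

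\begin{lem}\label{green}
For every $x$ we have
\begin{equation}\label{G1}
G_z(x)\le CR^2e^{-c|x-z|/R},\qquad\sum_zG_z(x)^2\le CR^2.
\end{equation}
If (\ref{eta}) holds, then $G_z(x)\le C\Y(z)^n\mathcal G(x-z)$, where
$$\mathcal G(x)=e^{-c|x|/R}\cdot\begin{cases}(1+|x|)^{2-n},& n\ge3,\\ \log\big(2+R/(1+|x|)\big),& n=2.\end{cases}$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{green}}: Let $G=G_0$, $\varrho(x)=|\bar a^{-1/2}x|$ and $m(r)=\max_{\varrho=r}G$. The function $\varrho$ is convex, $|\nabla\varrho|\le1$, and $|x|/\sqrt K\le\varrho\le|x|$. Therefore $\exp(-\varrho/(\sqrt KR))$ is a supersolution of $\LL$ away from $0$, and
\begin{equation}\label{exp}
m(s)\le e^{-(s-r)/(\sqrt KR)}m(r)\quad\mbox{for }s\ge r\ge2K.
\end{equation}
Together with $G\le R^2$ this gives the first bound in (\ref{G1}).

For the second, let $w=\sum c_zG_z$ be a finite sum with $c_z\ge0$, and choose $x_0$ with $w(x_0)\ge\frac12\sup w$. Apply Theorem B(a) in $B_{C_0R}(x_0)$ to $w-(C_0R)^{-2}(\sup w)\pi(\cdot-x_0)$, with $C_0$ large. We find
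$$\sup w\le CR\|\LL w\|_{L^n(\R^n)}\le CR\Big(\sum c_z^n\Big)^{1/n}\le CR\Big(\sum c_z^2\Big)^{1/2},$$
and the bound follows by duality.

Now assume (\ref{eta}). Let $r_0$ be the maximum of $\Y$ and a large constant. If $4\sqrt Kr_0>R$, the claim follows from (\ref{G1}) with a smaller $c$. Otherwise let $r_k=2^kr_0$, let $J$ be the largest integer with $4\sqrt Kr_J\le R$, and put
$$d_k=m(r_k)-m(r_{k+1})\ge0,\qquad\nu=2^{2-n}.$$
Since $a:D^2G\ge-1$, the maximum principle in $\{\varrho<r_1\}$ and (\ref{exp}) give $\sup G\le m(r_1)+Cr_0^2$. In particular $d_0\le Cr_0^2$.

We use a three spheres argument. For $k\le J$ let $D=\{r_k<\varrho<r_{k+2}\}$. Let $h$ solve $\bar a:D^2h=0$ in $D$, with $h=1$ on the inner boundary and $h=0$ on the outer one, and extend it smoothly. It is a function of $\varrho$ in $D$, and it equals $\nu/(1+\nu)$ where $\varrho=r_{k+1}$. In $D$ we have $a:D^2G=R^{-2}G\ge0$. Lemma \ref{comp}, with $r=4\sqrt Kr_k$, compares $G-m(r_{k+2})$ with $(d_k+d_{k+1})h$ and gives
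$$d_{k+1}\le\Big(\frac\nu{1+\nu}+Cr_k^{-\beta}\Big)(d_k+d_{k+1}).$$
Thus $d_{k+1}\le\nu(1+Cr_k^{-\beta})d_k$. The product of the factors $1+Cr_k^{-\beta}$ is bounded, so $d_k\le C\nu^kr_0^2$ for $k\le J$. Since $r_J\ge cR$, (\ref{exp}) gives $m(r_J)\le Cd_J$. Therefore
$$m(r_k)\le Cr_0^2\sum_{j=k}^J\nu^j\qquad\mbox{for }0\le k\le J.$$
This is the claim for $r_0\le\varrho\le r_J$. For $\varrho<r_0$ use the bound on $\sup G$, and for $\varrho>r_J$ use (\ref{exp}). $\Box$

\medskip

Let $\omega^z$ be obtained from $\omega$ by replacing $\omega_z$ with an independent copy. A superscript $z$ will mean that a quantity is evaluated at $\omega^z$. We need a one-sided form of the Efron-Stein inequality, see \cite{BBLM}.

\medskip

\emph{Lemma C: Let $Z$ be a bounded function of $\omega$ and let $V=\big(\sum_z((Z-Z^z)^+)^2\big)^{1/2}$. Then $\|Z-\E Z\|_p\le C_p\|V\|_p$ for $p=2,4,8,\dots$}

\medskip

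Indeed, $p=2$ is the Efron-Stein inequality. For larger $p$ assume $\E Z=0$ and apply the case $p=2$ to the increasing function $Z|Z|^{p/2-1}$ of $Z$. Where $Z>Z^z$ we have $|Z^z|\le|Z|+V$, so
$$\|Z\|_p^p\le\|Z\|_{p/2}^p+C\E\big[(|Z|+V)^{p-2}V^2\big].$$
Young's inequality and induction complete the argument.

The operators $F$ and $F^z$ agree outside $\bar B_K(z)$, and they differ by at most $C(1+|M|)$. By (\ref{f3}) for $\omega^z$ and the convexity of $F$,
\begin{align*}
F^z(A+D^2\phi^z,x)&\ge F(A+D^2\phi^z,x)-C\X^z(z)^2\xi(x-z)\\
&\ge F(A+D^2\phi,x)+a:D^2(\phi^z-\phi)-C\X^z(z)^2\xi(x-z).
\end{align*}
In view of (\ref{cor}) this says that $\LL(\phi-\phi^z)\le C\X^z(z)^2\xi(\cdot-z)$. Hence
\begin{equation}\label{key2}
\phi-\phi^z\le C\X^z(z)^2G_z.
\end{equation}
The same operator $\LL$ appears for every $z$. For $Z=\phi(x)$ we obtain
$$V^2\le C\sum_z\X^z(z)^4G_z(x)^2.$$
In case (i) we use the second bound in (\ref{G1}) for $|z-x|\le R^2$ and the first for the other $z$. The maximum of $\X^z(z)$ over $|z-x|\le R^2$ has $L^p$ norm $O(R^\delta)$ for all $p$ and $\delta$, so $\|V\|_p\le CR^{1+\delta}$. In case (ii), Lemma \ref{green} and the inequalities of Minkowski and H\"older give
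$$\|V\|_p^2\le C\sum_z\mathcal G(x-z)^2\le C\mu(R)^2.$$
By Lemma C, $\phi(x)-\E\phi(x)$ satisfies the bounds of Theorem \ref{thm2}.

It remains to estimate the mean. The function $\E\phi$ is periodic and has bounded Hessian by (\ref{f3}), so its oscillation is at most $C$. Thus $\chi=\phi-\E\phi(0)$ also satisfies the bounds of the theorem. Since
$$F(A+D^2\chi,x)=\bar F(A)+R^{-2}\E\phi(0)+R^{-2}\chi,$$
inequality (\ref{test}) gives $|\E\phi(0)|\le C\langle\chi\rangle_n$. This proves both estimates.

Finally let $n\ge5$ in case (ii), and return to the original operator. The fields $\phi^A_R$ are bounded in $L^2(\mathbb P;L^2_{\rm loc})$, so they have a stationary weak limit $\phi$ along a sequence $R\to\infty$. By (\ref{N}), which did not use smoothness, $A+D^2\phi=N$ and $F(A+D^2\phi,x)=\bar F(A)$. Theorem \ref{thm2} is proved.

\medskip
\noindent{\bf Step five: Proof of Theorem \ref{thm1}}
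\medskip

Let $F$ be smooth and let $\sigma=\min\{n/2,2\}$. Since $\bar F\in C^\infty$, (\ref{quad}) holds with $\Lambda$ locally bounded in $A$. Theorem \ref{thm2}, (\ref{f3}) and the inequality $\|\phi\|_{C^1(B)}\le C(\|\phi\|_{L^1(B)}+\|D^2\phi\|_{L^\infty(B)})$ on a fixed ball $B$ give $\phi,\nabla\phi\prec R^{2-\sigma}$. By (\ref{dA}), $\partial_A^m\phi\prec R^2$ for every $m$. Apply (\ref{int}) in $L^p(\mathbb P;C^\gamma(B_{K+n}))$, with $\tau$ a small negative power of $R$ and $m$ large. We get
\begin{equation}\label{dphi}
\partial_A^k\phi\prec R^{2-\sigma}\quad\mbox{for all }k\ge0.
\end{equation}

The leading error will be $\nabla\partial_A\phi$, which has to be bounded with no loss when $n\ge3$. Let $\dot\phi=\partial_R\phi$. Differentiating (\ref{cor}) in $R$ and then in $A$, we find
$$\LL\dot\phi=2R^{-3}\phi,\qquad\LL\partial_A\dot\phi=2R^{-3}\partial_A\phi+\partial_Aa:D^2\dot\phi.$$
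By Lemma \ref{reg} the first equation gives $D^2\dot\phi\prec R^{-1-\sigma}$. By (\ref{dA}) and (\ref{dphi}) the right side of the second is then $\prec R^{-1-\sigma}$, so $\nabla\partial_A\dot\phi\prec R^{-\sigma}$. Integrating in $R$,
\begin{equation}\label{grad}
\|\nabla\partial_A\phi^A_R(x)\|_p\le C+C\int_1^Rr^{-\sigma+\delta}dr\le\begin{cases}C,& n\ge3,\\ CR^\delta,& n=2,\end{cases}
\end{equation}
where we took $\delta<1/2$.

The operator $\bar F$ is smooth, convex and uniformly elliptic. So $u\in C^\infty(\bar U)$ by the global Evans-Krylov and Schauder estimates \cite[Chapter 17]{GiT}. Extend $u$ to a smooth function with compact support, and take $K_0\ge\sup|D^2u|$. Let $R=1/\e$ and define
$$A(y)=D^2u(\e y),\qquad\chi(y)=\phi^{A(y)}_R(y),\qquad W(y)=\e^{-2}u(\e y)+\chi(y).$$
We have $|\nabla A|\le C\e$ and $|D^2A|\le C\e^2$. By the chain rule, (\ref{cor}) and (\ref{hom}),
$$F(D^2W,y)=f(\e y)+h(y)\quad\mbox{in }U/\e,$$
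where
$$|h|\le C\e|\nabla\partial_A\phi|+C\e^2\big(|\phi|+|\partial_A\phi|+|\partial_A^2\phi|\big),$$
and the right side is evaluated at $y$ and at the deterministic matrix $A(y)$. By (\ref{dphi}) and (\ref{grad}), uniformly in $y$,
\begin{equation}\label{res}
\|h(y)\|_p\le C\e\ \mbox{ if }n\ge3,\qquad\|h(y)\|_p\le C\e^{1-\delta}\ \mbox{ if }n=2.
\end{equation}
The function $\e^{-2}u^\e(\e y)$ solves the same equation without $h$, and it differs from $W$ by $\chi$ on the boundary. Theorem B(a) gives
$$\sup_U|u^\e-u|\le2\e^2\sup_{U/\e}|\chi|+C\Big(\e^n\int_{U/\e}|h|^n\Big)^{1/n}.$$
For $p\ge n$ the $L^p(\mathbb P)$ norm of the last term obeys the bound in (\ref{res}), by Jensen's inequality. For the first term we use $\|\chi(y)\|_p+\|\nabla\chi(y)\|_p\le CR^{2-\sigma+\delta}$. Morrey's inequality on each of $O(R^n)$ unit cubes covering $U/\e$ gives, for $p>n$,
$$\Big\|\e^2\sup_{U/\e}|\chi|\Big\|_p\le C\e^{\sigma-\delta-n/p}.$$
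We may take $p$ as large and $\delta$ as small as we like. Since $\sigma\ge3/2$ for $n\ge3$ and $\sigma=1$ for $n=2$, Theorem \ref{thm1} follows. $\Box$

\end{document}
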